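\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\DeclareMathOperator{\dv}{div}
\newcommand{\T}{\mathbb{T}^{2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ot}{\mathbin{\mathring{\otimes}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks

\begin{document}
\title[Sharp non-uniqueness in law for the SQG equations]{Non-uniqueness in law of the surface quasi-geostrophic equations with linear multiplicative noise: the sharp range of dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the momentum formulation of the generalized surface quasi-geostrophic equations with dissipation $\Lambda^{\gamma_1}$, transport velocity $\Lambda^{2-\gamma_2}v$, and linear multiplicative noise. Among solutions that are continuous in time with values in the energy space, uniqueness in law holds if and only if $\gamma_1>3-\frac{\gamma_2}{2}$. At and below this exponent, every initial datum of finite energy admits infinitely many global, probabilistically strong solutions with distinct laws. For $\gamma_2=1$ this gives non-uniqueness for all $\gamma_1\le\frac52$, where $\gamma_1<\frac32$ was known. Without noise, the endpoint case $\gamma_1=\gamma_2=2$ shows that weak solutions of the two-dimensional Navier-Stokes equations are not unique in $C_tL^2_x$. The proof writes the nonlinearity as the divergence of an integrable stress, and uses an iteration that reduces the size of the Reynolds stress only by a multiple of its square.
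\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Random forcing and strong dissipation are the two mechanisms most often expected to single out one solution of a hydrodynamic equation. Convex integration has shown that the usual types of noise fail to do so when the dissipation is weak. For the surface quasi-geostrophic (SQG) equations, however, the known non-uniqueness results in the energy space stop one full derivative short of the dissipation at which the energy is scaling-critical. This manuscript closes that gap, the critical case included.

\subsection{Review of past works}
Let $\T\triangleq(\R/2\pi\mathbb Z)^2$, $\Lambda\triangleq(-\Delta)^{1/2}$, and $x^\perp\triangleq(-x_2,x_1)$. For $\gamma_1>0$, $\gamma_2\in(0,2]$, $\sigma\in\R$, and an $\R$-valued Wiener process $B$, we consider
\begin{equation}\label{sqg}
\begin{split}
&dv+[(u\cdot\nabla)v-(\nabla v)^T\cdot u+\nabla p+\Lambda^{\gamma_1}v]dt=\sigma v\,dB,\\
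&u=\Lambda^{2-\gamma_2}v,\qquad\nabla\cdot v=0.
\end{split}
\end{equation}
The scalar $\theta=-\nabla^\perp\cdot v$ solves the generalized SQG equations. The case $\gamma_2=1$ is that of the SQG equations, and $\gamma_1=\gamma_2=2$ gives the two-dimensional (2D) Navier-Stokes equations. The energy space $H$ consists of the mean-zero, divergence-free vector fields with
\[
\norm{v}_H\triangleq\norm{\Lambda^{1-\gamma_2/2}v}_{L^2}<\infty .
\]
On $\R^2$ this norm is invariant under the scaling $\lambda^{\gamma_1+\gamma_2-3}v(\lambda^{\gamma_1}t,\lambda x)$ of the deterministic equations precisely when $\gamma_1$ equals the Lions exponent
\[
\gamma_*\triangleq3-\frac{\gamma_2}{2}\in[2,3).
\]

Let first $\gamma_2=1$, so that $\gamma_*=\frac52$. Buckmaster, Shkoller, and Vicol \cite{BSV19} proved non-uniqueness for the deterministic equations with $\gamma_1<\frac32$; see \cite{CKL21} for stationary solutions. For the inviscid equations, the Onsager exponent was reached in \cite{DGR24,IL24}, and Bru\`e, Jin, and Nguyen \cite{BJN26} obtained non-uniqueness with $\theta\in C_tL^{4/3+}_x$ for a dense set of data. Gismondi and Radu \cite{GR25} treated all $\gamma_1\le2$, but their stationary solutions are constructed below the regularity of $H$ and solve the equations in a paraproduct sense. For non-uniqueness produced by an external force, see \cite{MS26}.

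Non-uniqueness in law via convex integration originates with Hofmanov\'a, Zhu, and Zhu \cite{HZZ19}. The SQG equations with additive noise were treated in \cite{HZZ22,Y23a}. The work closest to ours is that of Yamazaki \cite{Y23b}, who proved non-uniqueness in law for \eqref{sqg} with $\sigma=1$, $\gamma_2=1$, and $\gamma_1\in(0,\frac32)$. The solution there belongs to $C_tC_x^{1/2+\iota}$ and is probabilistically strong up to a stopping time, and its initial datum is an output of the construction. Walker and Yamazaki \cite{WY24} prescribed the energy in the same range and left the case of a prescribed datum open.

For the fractional Navier-Stokes equations, non-uniqueness in $C_tL_x^2$ strictly below the Lions exponent is known from \cite{BV19,LT20} in three dimensions and \cite{LQ20} in two. With the full Laplacian in 2D, Cheskidov and Luo \cite{CL23} proved non-uniqueness in $C_tL^p_x$ for $p<2$, while uniqueness holds in $C_tL^{2,1}_x$; see Lemari\'e-Rieusset \cite{LR24} and also \cite{R26}. In dimension $n\ge3$, uniqueness holds in $C_tL^n_x$ \cite{FLT00,LM01}. This is sometimes quoted for $n=2$ as well, e.g.\ in the abstract of \cite{CL23}. The proofs do not cover that case, in which the nonlinear stress is merely integrable, and we will see that the statement is false there.

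\begin{remark}\label{difficulty}
Intermittent schemes cancel the Reynolds stress by a perturbation $w$ whose dissipative error is negligible. Let $\mathcal B$ be the anti-divergence operator. If $w$ has frequency about $\lambda$, Bernstein's inequality gives
\[
\norm{\mathcal B\Lambda^{\gamma_1}w}_{L^1}\gtrsim\lambda^{\gamma_1-\gamma_*}\norm{w}_H .
\]
At $\gamma_1=\gamma_*$, a perturbation of size $m^{1/2}$, as needed to cancel a stress of size $m\ll1$, therefore creates an error of size $m^{1/2}\gg m$, however much it is concentrated.
\end{remark}

\section{Statement of main results}
\subsection{Statements of Theorems \ref{T1}--\ref{T3}}
Fix $(\Omega,\mathcal F,(\mathcal F_t)_{t\ge0},\mathbf P)$ satisfying the usual conditions, on which $B$ is an $(\mathcal F_t)$-Wiener process. For a separable Banach space $X$, let $\mathcal S(X)$ be the set of adapted processes $f$ with paths in $C([0,\infty);X)$ such that $\mathbb E\sup_{t\le T}\norm{f(t)}_X^p<\infty$ for all finite $T$ and $p$.

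When tested against a smooth divergence-free field, the nonlinear term of \eqref{sqg} extends uniquely from smooth $v$ to a continuous quadratic form on $H$; see Lemma \ref{stress}. For $\gamma_2=1$ this is the commutator formulation used in \cite{BSV19,Y23b}.

\begin{define}
A solution to \eqref{sqg} is an adapted process with paths in $C([0,\infty);H)$ that satisfies the time-integrated It\^o form of \eqref{sqg} against every smooth field in $H$. It is probabilistically strong if it is adapted to the augmented filtration of $B$.
\end{define}

\begin{theorem}\label{T1}
Let $\gamma_2\in(0,2]$, $\gamma_1\in(0,\gamma_*]$, and $\sigma\in\R$. For every $V\in\mathcal S(H)$, $T>0$, $p\in[1,\infty)$, and $\epsilon>0$, there is a solution $v\in\mathcal S(H)$ to \eqref{sqg} such that
\[
v(0)=V(0)\qquad\text{and}\qquad\mathbb E\sup_{t\le T}\norm{v(t)-V(t)}_{L^1}^p\le\epsilon .
\]
\end{theorem}

\begin{theorem}\label{T2}
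Let $\gamma_2\in(0,2]$, $\sigma\in\R$, and $v^{\rm in}\in H$.
\begin{enumerate}
\item If $0<\gamma_1\le\gamma_*$, then for every $T>0$ there are probabilistically strong solutions $v_n\in\mathcal S(H)$, $n\in\mathbb N$, starting from $v^{\rm in}$, such that the laws of $v_n(T)$ are pairwise distinct and $\norm{v_n(T)}_H\to\infty$ in probability.
\item If $\gamma_1>\gamma_*$, then path-wise uniqueness and uniqueness in law hold for solutions starting from $v^{\rm in}$.
\end{enumerate}
\end{theorem}

Taking $\sigma=0$ and $\gamma_1=\gamma_2=2$ gives a deterministic consequence.

\begin{corollary}
For every mean-zero, divergence-free datum in $L^2(\T)$, the unforced 2D Navier-Stokes equations have infinitely many weak solutions in $C([0,\infty);L^2(\T))$.
\end{corollary}

For $\gamma_2=1$ and $\gamma_1<\frac32$, the solutions of \cite{Y23b} are more regular than ours. We claim neither their H\"older bound nor the $L^2_t\dot H^{1/2+\iota}_x$ bound of \cite[Definition 4.1]{Y23b}, and we claim no energy inequality. The next result shows that the H\"older bound has to be given up as soon as $\gamma_1\ge\frac32$, and the Sobolev bound at the endpoint.

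\begin{theorem}\label{T3}
Let $\iota>0$. Path-wise uniqueness holds
\begin{enumerate}
\item for $\gamma_2=1$ and $\gamma_1\ge\frac32$, among solutions with paths in $L^\infty_{\rm loc}([0,\infty);C^{1/2+\iota})$;
\item for $\gamma_1=\gamma_*$, among solutions with paths in $L^2_{\rm loc}([0,\infty);\dot H^{1-\gamma_2/2+\iota})$.
\end{enumerate}
\end{theorem}

\subsection{New ideas to overcome the difficulties}
First, the difficulties in \cite{Y23b} come from the fact that the nonlinear term is not in divergence form. Modulo a gradient, it is a superposition of Euler nonlinearities, and hence the divergence of a stress that is bounded in $L^1$ by the energy (Lemma \ref{stress}). This is a resolvent version of the stress-energy tensor used for Riesz interactions, e.g.\ by Serfaty \cite{S20}.

Second, to get around Remark \ref{difficulty}, we do not cancel the Reynolds stress. We rearrange a stress of mass $m$ into rapidly moving concentrated bumps with the same mass and the same time average, and let $w$ be the \emph{linear} response to this rearrangement. Then $\norm{w}_H\approx m$. The quadratic stress of $w$ has a favorable sign and lowers the mass from $m$ to $m-cm^2$. This recursion decays like $1/q$, so the increments are square-summable. Because they are almost orthogonal, their sum converges in $H$.

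Several ingredients have precedents. Reconstructing a stress from time averages of a moving concentrated profile is the idea of Bru\`e, Colombo, and Kumar \cite{BCK24}, adapted to the SQG equations in \cite{BJN26}. Our profile solves a linear rather than a nonlinear equation, and is related to the temporal correctors of \cite{BV19}; our second corrector is of the type used in \cite{CL23}. A gain quadratic in the defect appears in De Lellis and Sz\'ekelyhidi \cite{DS09}, and the rate $1/q$ recalls the logarithmic singularities behind non-uniqueness for a critical semilinear heat equation \cite{NS85,T02}. For the stochastic Navier-Stokes equations, data were prescribed in \cite{HZZ21}, and moments replaced stopping times in \cite{CDZ22}. See \cite{Z26} for a recent construction in a borderline stationary problem.

Section \ref{S3} contains preliminaries. Section \ref{S4} proves Theorem \ref{T2}, assuming Theorem \ref{T1}, as well as Theorem \ref{T3}. Section \ref{S5} proves Theorem \ref{T1}.

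\section{Preliminaries}\label{S3}
We use $\hat f(k)\triangleq\int fe^{-ik\cdot x}dx$ on both $\T$ and $\R^2$. On $\T$, $|x|$ is the distance to the origin. We write $\PP$ for the projection onto mean-zero, divergence-free fields, and $\Pi_K$ for the Fourier projection onto $|k|\le K$. For $f\in L^1(\R^2)$ and $\lambda\ge1$, set
\begin{equation}\label{per}
f_\lambda(x)\triangleq\sum_{n\in\mathbb Z^2}\lambda^2f(\lambda(x+2\pi n)),\qquad\text{so that}\quad\widehat{f_\lambda}(k)=\hat f(k/\lambda).
\end{equation}

Let $\mathbb M$ be the space of symmetric trace-free $2\times2$ matrices, with inner product $\langle A,A'\rangle\triangleq2\operatorname{tr}(AA')$. All stresses take values in $\mathbb M$. Let $a\ot b$ be the symmetric trace-free part of $a\otimes b$. For unit vectors $e$,
\begin{equation}\label{alg}
|a\ot b|=|a||b|,\qquad\langle e\ot e,a\ot a\rangle=(a\cdot e)^2-(a\cdot e^\perp)^2,
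\end{equation}
and every unit element of $\mathbb M$ has the form $e\ot e$.

The operator $\mathcal Bf\triangleq\Delta^{-1}(\nabla\PP f+(\nabla\PP f)^T)$ is $\mathbb M$-valued and satisfies $\dv\mathcal Bf=\PP f$. We recall a standard fact: a multiplier that is smooth away from the origin and homogeneous of degree $s$, once smoothly localized to $|k|\approx N$, has a kernel with $L^1(\T)$-norm $O(N^s)$. Summing over dyadic $N\ge1$ shows that, for each unit vector $e$, there is $G_e\in L^1(\T;\mathbb M)$ with $\mathcal B(ef)=G_e*f$ for scalar $f$.

For $\gamma,t>0$, the bounds $|\hat A(k)|\le\norm{A}_{L^1}$ and $\sum_{k\ne0}|k|^{4-\gamma_2}e^{-2t|k|^\gamma}\lesssim t^{-2\gamma_*/\gamma}$ give
\begin{equation}\label{heat}
\norm{e^{-t\Lambda^\gamma}\PP\dv A}_H\lesssim t^{-\gamma_*/\gamma}\norm{A}_{L^1}.
\end{equation}

Define a measure on $[0,\infty)$ by $\nu(dr)\triangleq\pi^{-1}\sin(\pi\gamma_2/2)r^{-\gamma_2/2}dr$ if $\gamma_2<2$, and let $\nu$ be the unit mass at $0$ if $\gamma_2=2$. For $z>0$,
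\begin{equation}\label{nu}
\int\frac{\nu(dr)}{r+z}=z^{-\gamma_2/2},\qquad\int\frac{z^2\,\nu(dr)}{(r+z)^2}=\frac{\gamma_2}{2}z^{1-\gamma_2/2}.
\end{equation}
The first identity is classical, and the second follows by differentiation. On mean-zero fields let $J_r\triangleq-\Delta(r-\Delta)^{-1}$. For $r>0$, $\mathrm{Id}-J_r=r(r-\Delta)^{-1}$ is convolution with a probability density. Hence $J_r$ has norm at most $2$ on every $L^p$. Set
\[
\Q(f,g)\triangleq\int J_rf\ot J_rg\,\nu(dr),\qquad\mathcal E(f)\triangleq\int|J_rf|^2\,\nu(dr).
\]

\begin{lemma}\label{stress}
For $f,g\in H$,
\begin{equation}\label{Qbound}
|\Q(f,g)|\le\mathcal E(f)^{\frac12}\mathcal E(g)^{\frac12},\quad\norm{\mathcal E(f)}_{L^1}\le\norm{f}_H^2,\quad\norm{\Q(f,g)}_{L^1}\le\norm{f}_H\norm{g}_H.
\end{equation}
If $v\in H$ is smooth and $u=\Lambda^{2-\gamma_2}v$, then
\[
\PP[(u\cdot\nabla)v-(\nabla v)^T\cdot u]=\PP\dv\Q(v,v).
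\]
\end{lemma}
\begin{proof}
The bounds follow from \eqref{alg}, the Cauchy-Schwarz inequality, Plancherel's theorem, and \eqref{nu}. Next, $(u\cdot\nabla)v-(\nabla v)^T\cdot u=u^\perp(\nabla^\perp\cdot v)$, and $u=\int J_rv\,\nu(dr)$ by \eqref{nu}. Fix $r$ and write $U\triangleq J_rv=\nabla^\perp\Psi$ with $\Psi$ mean-zero. Then $U^\perp=-\nabla\Psi$ and $\nabla^\perp\cdot v=\Delta\Psi-r\Psi$, so
\[
U^\perp(\nabla^\perp\cdot v)=U^\perp(\nabla^\perp\cdot U)+r\Psi\nabla\Psi=\dv(U\ot U)+\tfrac r2\nabla\Psi^2 .
\]
Apply $\PP$ and integrate against $\nu$.
\end{proof}

\begin{lemma}\label{weak}
For $p\in[1,2]$,
\begin{equation}\label{low}
\norm{\Q(\Pi_Kf,g)}_{L^p}\le C_K\norm{f}_H\norm{g}_{L^p}.
\end{equation}
Consequently, if $w$ stays bounded in $H$ and $\norm{w}_{L^1}\to0$, then
\[
\norm{\Q(f,w)}_{L^1}+|\langle f,w\rangle_H|\to0
\]
uniformly for $f$ in a compact subset of $H$.
\end{lemma}
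\begin{proof}
We have $\norm{J_r\Pi_Kf}_{L^\infty}\le C_K(1+r)^{-1}\norm{f}_H$, and $(1+r)^{-1}$ is $\nu$-integrable. This gives \eqref{low}. Also $|\langle\Pi_Kf,w\rangle_H|\le C_K\norm{f}_H\norm{w}_{L^1}$. By \eqref{Qbound}, the contribution of $f-\Pi_Kf$ is uniformly small for large $K$.
\end{proof}

Finally, put $\Gamma(t)\triangleq e^{\sigma B(t)-\sigma^2t/2}$, so that $\Gamma^{\pm1}\in\mathcal S(\R)$. By It\^o's formula and Lemma \ref{stress}, $v$ solves \eqref{sqg} if and only if $y\triangleq\Gamma^{-1}v$ satisfies almost surely, in distributions,
\begin{equation}\label{rpde}
\mathcal Ly+\Gamma\,\PP\dv\Q(y,y)=0,\qquad\mathcal L\triangleq\partial_t+\Lambda^{\gamma_1}.
\end{equation}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S4}
\begin{proof}[Proof of Theorem \ref{T2} (1) assuming Theorem \ref{T1}]
Work with the augmented filtration of $B$, and fix $f\in H$ with $\norm{f}_{L^1}=1$. Theorem \ref{T1} with $V(t)=v^{\rm in}+ntf/T$ gives solutions $v_n$ with
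\[
\mathbb E\norm{v_n(T)-v^{\rm in}-nf}_{L^1}\le\tfrac13 .
\]
The means $\mathbb Ev_n(T)$ are therefore pairwise distinct. Since $\norm{\cdot}_{L^1}\le2\pi\norm{\cdot}_H$, Markov's inequality shows that $\norm{v_n(T)}_H\to\infty$ in probability.
\end{proof}

For the uniqueness statements, let $y_1,y_2$ solve \eqref{rpde} with the same datum and the same path $\Gamma$. Put $z\triangleq y_1-y_2$ and $\Sigma\triangleq y_1+y_2$. Solving for each Fourier mode gives
\begin{equation}\label{duh}
z(t)=-\int_0^t\Gamma(s)e^{-(t-s)\Lambda^{\gamma_1}}\PP\dv\Q(\Sigma,z)(s)\,ds .
\end{equation}
We work on a fixed interval $[0,T]$, and constants may depend on the paths.

\begin{proof}[Proof of Theorem \ref{T2} (2)]
By \eqref{heat} and \eqref{Qbound},
\[
\norm{z(t)}_H\le C\int_0^t(t-s)^{-\gamma_*/\gamma_1}\norm{z(s)}_H\,ds .
\]
The kernel is integrable, so $z=0$. Moreover, the pairs of continuous paths $(\Gamma,y)$ that satisfy \eqref{rpde} with $y(0)=v^{\rm in}$ form a closed subset of a Polish space. We have just shown that its projection onto $\Gamma$ is injective. By the Lusin-Souslin theorem, $y$ is a fixed Borel function of $\Gamma$, which gives uniqueness in law.
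\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $\iota<\frac12$.

(1) Let $b\triangleq\frac{1-\iota}{2}$. The kernel of $\mathrm{Id}-J_r$ has unit mass and length scale $r^{-1/2}$. Using this for $\Sigma$ and Plancherel's theorem for $z$,
\[
\norm{J_r\Sigma}_{L^\infty}\lesssim(1+r)^{-\frac14-\frac\iota2}\norm{\Sigma}_{C^{1/2+\iota}},\qquad\norm{J_rz}_{L^2}\le(1+r)^{-\frac b2}\norm{z}_{\dot H^b}.
\]
The product is $\nu$-integrable, so $\norm{\Q(\Sigma,z)}_{L^2}\le C\norm{z}_{\dot H^b}$. Hence \eqref{duh} gives
\[
\norm{z(t)}_{\dot H^b}\le C\int_0^t(t-s)^{-(1+b)/\gamma_1}\norm{z(s)}_{\dot H^b}\,ds .
\]
As $1+b<\gamma_1$, we conclude that $z=0$.

(2) Apply Young's inequality in time to each mode of \eqref{duh}. Since $\gamma_1=\gamma_*$,
\[
\norm{\Lambda^\iota z}_{L^2(0,t;H)}\le C\norm{\Q(\Sigma,z)}_{L^2(0,t;H^{\iota-1})}.
\]
The embeddings $L^{2/(2-\iota)}\subset H^{\iota-1}$ and $H^\iota\subset L^{2/(1-\iota)}$ yield
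\[
\norm{\Q(f,z)}_{H^{\iota-1}}\lesssim\int\norm{J_rf}_{L^2}\norm{J_r\Lambda^\iota z}_{L^2}\,\nu(dr)\le\norm{f}_H\norm{\Lambda^\iota z}_H .
\]
Use this with $f=\Sigma-\Pi_K\Sigma$, which is uniformly small in $H$ for large $K$, and use \eqref{low} for $\Pi_K\Sigma$. Absorbing the small term, we obtain $\norm{\Lambda^\iota z}_{L^2(0,t;H)}\le C\norm{z}_{L^2(0,t;H)}$ for $t\le T$. It follows that $\norm{z}_{L^2(0,t;H)}\le2\norm{\Pi_{K'}z}_{L^2(0,t;H)}$ for some $K'$ independent of $t$. Finally, \eqref{duh} and \eqref{Qbound} give $\norm{\Pi_{K'}z(t)}_H\le C\norm{z}_{L^2(0,t;H)}$. Gronwall's inequality now implies $z=0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}
Throughout this section $0<\gamma_1\le\gamma_*$.

\subsection{Setups}
We call $(y,R)\in\mathcal S(H)\times\mathcal S(L^1(\T;\mathbb M))$ \emph{admissible} if $R(0)=0$ and, almost surely in distributions,
\begin{equation}\label{relax}
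\mathcal Ly+\Gamma\,\PP\dv\Q(y,y)=\PP\dv R .
\end{equation}

\begin{proposition}\label{P1}
For every $Y\in\mathcal S(H)$, $T>0$, $p\ge1$, and $\epsilon>0$, there is an admissible pair $(y_0,R_0)$ with $y_0(0)=Y(0)$ and $\mathbb E\sup_{t\le T}\norm{y_0-Y}_H^p\le\epsilon^p$.
\end{proposition}
\begin{proof}
Let $z(t)\triangleq e^{-t\Lambda^{\gamma_1}}Y(0)$, and define
\[
F(t)\triangleq\Gamma(t)e^{\sqrt t\Delta}\Q(z,z)(t),\qquad\tilde z(t)\triangleq-\int_0^te^{-(t-s)\Lambda^{\gamma_1}}\PP\dv F(s)\,ds .
\]
Then $F\in\mathcal S(L^1)$ and $F(0)=\Q(Y(0),Y(0))$. By \eqref{heat} with $\gamma=2$,
\[
\norm{\PP\dv F(s)}_H\lesssim s^{-\gamma_*/4}\Gamma(s)\norm{Y(0)}_H^2 .
\]
Since $\gamma_*<4$, we have $\tilde z\in\mathcal S(H)$ and $\tilde z(0)=0$.

Extend $g\triangleq Y-z-\tilde z$ by zero to negative times. Let $f$ be the convolution in time of $\Pi_Kg$ with a mollifier supported in $(h,2h)$. Then $f$ is adapted, is smooth in $(t,x)$, and vanishes for $t\le h$. By dominated convergence, $\mathbb E\sup_{t\le T}\norm{f-g}_H^p\le\epsilon^p$ for suitable deterministic $K$ and $h$. Take
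\[
y_0\triangleq z+\tilde z+f,\qquad R_0\triangleq\Gamma\Q(y_0,y_0)-F+\mathcal B\mathcal Lf .\qedhere
\]
\end{proof}

The constants $c_0\in(0,1]$ and $C_0$ below come from Lemma \ref{block} and depend only on $\gamma_1$ and $\gamma_2$. To an admissible pair we associate the scalar processes
\begin{equation}\label{alpha}
m\triangleq\norm{R}_{L^1},\qquad\kappa\triangleq\frac{c_0}{1+\Gamma m}\in(0,1],\qquad\alpha\triangleq\kappa m .
\end{equation}
Note that $\Gamma\alpha\le c_0$. One step of the iteration acts on the portion $\kappa R$ of the stress, whose mass is $\alpha$.

\begin{proposition}\label{P2}
Let $(y,R)$ be admissible, $\mathcal Y\subset\mathcal S(H)$ finite, $T>0$, $p\ge1$, and $\epsilon>0$. Then there exist an admissible pair $(y+w,R')$ with $w(0)=0$, and a random variable $Z\ge0$ with $\norm{Z}_{L^p(\Omega)}\le\epsilon$, such that on $[0,T]$ and for all $f\in\mathcal Y$,
\begin{subequations}\label{step}
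\begin{align}
&\norm{R'}_{L^1}\le m-\tfrac{c_0}{2}\Gamma\alpha^2+Z,\label{stepa}\\
&\norm{w}_H^2\le C_0^2\alpha^2+Z,\qquad\norm{w}_{L^1}+|\langle w,f\rangle_H|\le Z.\label{stepb}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1} assuming Proposition \ref{P2}]
Apply Proposition \ref{P1} to $Y=\Gamma^{-1}V$, with exponent $2p$ and a small $\epsilon'>0$. Given $(y_q,R_q)$, apply Proposition \ref{P2} with horizon $T+q$, exponent $2p+q$, error $2^{-q-1}\epsilon'$, and $\mathcal Y=\{y_q-y_k:k\le q\}$. This produces $y_{q+1}=y_q+w_q$, $R_{q+1}$, and $Z_q$. Let $m_q,\alpha_q$ be as in \eqref{alpha}, and put $\bar Z_k\triangleq\sum_{q\ge k}Z_q$. Then $\norm{\bar Z_k}_{L^{2p+k}(\Omega)}\le2^{-k}\epsilon'$, and $\bar Z_k\to0$ almost surely.

Fix $T'>0$ and consider $k$ with $T+k\ge T'$. By \eqref{stepa}, on $[0,T']$ the continuous functions $m_q+\bar Z_q$, $q\ge k$, are non-increasing in $q$, and
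\begin{equation}\label{sum}
\frac{c_0}{2}\Gamma\sum_{q\ge k}\alpha_q^2\le m_k+\bar Z_k .
\end{equation}
Thus $\alpha_q(t)\to0$, and so $m_q(t)\to0$, for every $t\le T'$. By Dini's theorem, $m_q\to0$ uniformly on $[0,T']$, almost surely. For $q>k$, \eqref{stepb} and \eqref{sum} give on $[0,T']$
\begin{equation}\label{cauchy}
\norm{y_q-y_k}_H^2=\sum_{n=k}^{q-1}\left(\norm{w_n}_H^2+2\langle w_n,y_n-y_k\rangle_H\right)\le\frac{2C_0^2}{c_0\Gamma}(m_k+\bar Z_k)+3\bar Z_k .
\end{equation}
Hence $y_q$ converges almost surely in $C([0,T'];H)$, for every $T'$, to an adapted process $y$ with $y(0)=V(0)$. By \eqref{Qbound} we may pass to the limit in \eqref{relax}, so $y$ solves \eqref{rpde}. Letting $q\to\infty$ in \eqref{cauchy}, with $k$ large depending on the horizon and the desired moment, shows that $y\in\mathcal S(H)$.

Finally, $\sup_{t\le T}\norm{y-y_0}_{L^1}\le\bar Z_0$. By H\"older's inequality, the solution $v\triangleq\Gamma y$ satisfies
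\[
\Big\lVert\sup_{t\le T}\norm{v-V}_{L^1}\Big\rVert_{L^p(\Omega)}\le(1+2\pi)\epsilon'\Big\lVert\sup_{t\le T}\Gamma\Big\rVert_{L^{2p}(\Omega)}.
\]
It suffices to take $\epsilon'$ small.
\end{proof}

\subsection{The building block}
Let $\rho(x)\triangleq\frac1{2\pi}(1+|x|^2)^{-3/2}$ be the Poisson kernel, so that $\hat\rho(\xi)=e^{-|\xi|}$. Its periodization \eqref{per} satisfies
\begin{equation}\label{rho}
\norm{\rho_\lambda}_{L^1}=1,\qquad\rho_\lambda(x)\ge\tfrac{1}{2\pi}\lambda^2(1+\lambda|x|)^{-3}.
\end{equation}
The block will travel with speed
\[
\mu\triangleq\lambda^{\gamma_*-1}\ge\lambda,\qquad\text{so that}\quad\mu^2=\lambda^{4-\gamma_2}.
\]

\begin{lemma}\label{block}
There are $c_0\in(0,1]$ and $C_0>0$, depending only on $\gamma_1$ and $\gamma_2$, with the following property. Let $e$ be a unit vector, $M\triangleq e\ot e$, and $\eta>0$. For all sufficiently large $\lambda$, there are a smooth field $W_\lambda\in H$ and a smooth stress $E_\lambda$ such that
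\begin{enumerate}
\item[(a)] $(-\mu e\cdot\nabla+\Lambda^{\gamma_1})W_\lambda=\PP\dv(-\rho_\lambda M+E_\lambda)$ and $\norm{E_\lambda}_{L^1}\le\eta$;
\item[(b)] $\norm{W_\lambda}_H\le C_0$;
\item[(c)] as $\lambda\to\infty$, we have $\norm{W_\lambda}_{L^1}\to0$, $\mathcal B(\mu W_\lambda)\to G_e$ in $L^1$, and $\int_{|x|\ge\mathfrak d}\mathcal E(W_\lambda)\,dx\to0$ for every $\mathfrak d>0$;
\item[(d)] $\norm{-\rho_\lambda M+a\Q(W_\lambda,W_\lambda)}_{L^1}\le1-c_0a$ for all $a\in[0,c_0]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a smooth radial $\psi:\R^2\to[0,1]$ that equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Put
\[
\mathfrak m(\xi)\triangleq\frac{ie\cdot\xi}{ie\cdot\xi-|\xi|^{\gamma_1}}\ \text{ if }\gamma_1=\gamma_*,\qquad\mathfrak m\triangleq1\ \text{ if }\gamma_1<\gamma_* .
\]
For a small $\delta>0$, define
\[
\hat\phi(\xi)\triangleq e^{-|\xi|}\big[\psi(\xi/\delta)+(1-\psi(\xi/\delta))\mathfrak m(\xi)\big],\qquad W_\lambda\triangleq\mu^{-1}\PP(e\phi_\lambda).
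\]
Then $\phi$ is real, $\phi-\rho$ is a Schwartz function, $\int\phi=1$, and $|\hat\phi|\le e^{-|\xi|}$.

\emph{Proof of (a).} Note that $\PP(e\,(e\cdot\nabla\rho_\lambda))=\PP\dv(\rho_\lambda M)$. If $\gamma_1<\gamma_*$, then $\phi=\rho$, and the equation holds with $E_\lambda\triangleq\mu^{-1}\mathcal B\Lambda^{\gamma_1}(e\rho_\lambda)$. Pick $\gamma'\in(\max\{1,\gamma_1\},\gamma_*)$. Since $\norm{\Delta^2\rho_\lambda}_{L^1}\lesssim\lambda^4$, a dyadic decomposition gives
\[
\norm{E_\lambda}_{L^1}\lesssim\mu^{-1}\sum_NN^{\gamma'-1}\min\{1,(\lambda/N)^4\}\lesssim\lambda^{\gamma'-\gamma_*}\to0 .
\]
If $\gamma_1=\gamma_*$, then
\[
(-ie\cdot\xi+|\xi|^{\gamma_1})\hat\phi=(-ie\cdot\xi+|\xi|^{\gamma_1}\psi(\xi/\delta))\hat\rho .
\]
Evaluating at $\xi=k/\lambda$ shows that the equation holds with
\[
E_\lambda\triangleq\mu^{-1}\mathcal B\Lambda^{\gamma_1}\big(e\,\psi(D/(\delta\lambda))\rho_\lambda\big),
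\]
where $D\triangleq-i\nabla$. Since $\gamma_1\ge2$, the dyadic decomposition gives $\norm{E_\lambda}_{L^1}\lesssim\mu^{-1}(\delta\lambda)^{\gamma_1-1}=\delta^{\gamma_1-1}$. This is at most $\eta$ for small $\delta$.

\emph{Proof of (b).} Independently of $\delta$ and $e$,
\[
\norm{W_\lambda}_H^2\le\mu^{-2}\sum_{k\ne0}|k|^{2-\gamma_2}e^{-2|k|/\lambda}\le C_0^2 .
\]

\emph{Proof of (c).} As $\PP$ is bounded on $L^{3/2}$, we have $\norm{W_\lambda}_{L^1}\lesssim\mu^{-1}\norm{\phi_\lambda}_{L^{3/2}}\lesssim_\delta\mu^{-1}\lambda^{2/3}\to0$. Also $\mathcal B(\mu W_\lambda)=G_e*\phi_\lambda\to G_e$ in $L^1$, because $\phi$ is integrable with integral one.

For $\delta'\in(0,1)$, let $\phi^\flat\triangleq(1-\psi(D/\delta'))\phi$ and $W^\flat_\lambda\triangleq\mu^{-1}\PP(e\phi^\flat_\lambda)$. Then $\norm{W_\lambda^\flat}_H\le C_0$ and, with an absolute implicit constant,
\begin{equation}\label{rest}
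\norm{W_\lambda-W_\lambda^\flat}_H^2\le\mu^{-2}\sum_{0<|k|\le2\delta'\lambda}|k|^{2-\gamma_2}\lesssim(\delta')^2 .
\end{equation}
The function $\hat\phi^\flat$ is Schwartz and vanishes near the origin. Hence
\[
\xi\mapsto\frac{|\xi|^2}{r'+|\xi|^2}\Big(e-\frac{(e\cdot\xi)\xi}{|\xi|^2}\Big)\hat\phi^\flat(\xi)
\]
has all Schwartz seminorms $O((1+r')^{-1})$ for $r'\ge0$. Taking $r'=r/\lambda^2$ and using \eqref{per}, we find
\[
|J_rW^\flat_\lambda(x)|\lesssim\mu^{-1}\lambda^2(1+r/\lambda^2)^{-1}(1+\lambda|x|)^{-3}.
\]
Squaring and integrating by means of \eqref{nu} gives
\begin{equation}\label{dom}
\mathcal E(W^\flat_\lambda)(x)\le C_1\lambda^2(1+\lambda|x|)^{-6},
\end{equation}
where $C_1$ depends only on $\gamma_2$ and on $\phi^\flat$ up to rotation. By \eqref{rest} and \eqref{dom}, $\limsup_{\lambda\to\infty}\int_{|x|\ge\mathfrak d}\mathcal E(W_\lambda)\,dx\lesssim(\delta')^2$. As $\delta'$ is arbitrary, (c) follows.

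\emph{Proof of (d).} If $\delta\le\delta'/2$, then $\hat\phi^\flat=(1-\psi(\xi/\delta'))\mathfrak m\hat\rho$ does not depend on $\delta$. Write $Q^\flat\triangleq\Q(W_\lambda^\flat,W_\lambda^\flat)$, and let $\vartheta$ be the angle between $\xi$ and $e$. By \eqref{alg}, Plancherel's theorem, and \eqref{nu}, the integral $\int\langle M,Q^\flat\rangle dx$ is a Riemann sum. As $\lambda\to\infty$ it converges to
\[
g(\delta')\triangleq\frac{\gamma_2}{8\pi^2}\int_{\R^2}|\xi|^{2-\gamma_2}e^{-2|\xi|}(1-\psi(\xi/\delta'))^2|\mathfrak m|^2\sin^2\vartheta\,(\sin^2\vartheta-\cos^2\vartheta)\,d\xi .
\]
Here $|\mathfrak m|^2=\cos^2\vartheta/(\cos^2\vartheta+b)$, with $b=|\xi|^{2\gamma_1-2}$ if $\gamma_1=\gamma_*$ and $b=0$ otherwise. Symmetrizing under $\vartheta\mapsto\frac\pi2-\vartheta$ shows that the angular integral is positive:
\begin{multline*}
\int_0^{2\pi}\frac{\cos^2\vartheta\sin^2\vartheta\,(\sin^2\vartheta-\cos^2\vartheta)}{\cos^2\vartheta+b}\,d\vartheta\\
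=\frac12\int_0^{2\pi}\frac{\cos^2\vartheta\sin^2\vartheta\,(\sin^2\vartheta-\cos^2\vartheta)^2}{(\cos^2\vartheta+b)(\sin^2\vartheta+b)}\,d\vartheta>0 .
\end{multline*}
Thus $g(\delta')$ tends to some $g_0>0$ as $\delta'\to0$. Using \eqref{Qbound} and \eqref{rest}, fix $\delta'$, independently of $e$ and $\eta$, so that
\[
g(\delta')>\tfrac34g_0,\qquad\norm{\Q(W_\lambda,W_\lambda)-Q^\flat}_{L^1}\le\tfrac14g_0 .
\]
From now on we require $\delta\le\delta'/2$. By \eqref{rho} and \eqref{dom}, $|Q^\flat|\le C_2\rho_\lambda$, where $C_2\triangleq2\pi C_1$ is independent of $e$ and $\eta$. The inequality $\sqrt{s^2+h}\le s+\frac{h}{2s}$ gives pointwise
\[
|-\rho_\lambda M+aQ^\flat|\le\rho_\lambda-a\langle M,Q^\flat\rangle+\tfrac12a^2C_2^2\rho_\lambda .
\]
After integration, for large $\lambda$ the left side of (d) is at most $1-\frac12g_0a+\frac12C_2^2a^2$. So (d) holds with $c_0\triangleq\min\{1,\frac{g_0}{4},\frac{g_0}{2C_2^2}\}$.
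\end{proof}

\subsection{Proof of Proposition \ref{P2}}
Let $\eta>0$ be small. All parameters below are deterministic, and $\lambda$ is chosen last. We write $\bar\alpha\triangleq\sup_{t\le T}\alpha(t)$. The symbol $o(1)$ denotes a quantity that, for each fixed path, tends to zero as $\lambda\to\infty$ uniformly on $[0,T]$. Fix $\chi\in C_c^\infty((0,2);[0,1])$ with $\chi(s)+\chi(s+1)=1$ for $s\in[0,1]$; then $\int\chi=1$.

\subsubsection{Discretization of the stress}
Choose finitely many unit vectors $e_j$, with $M_j\triangleq e_j\ot e_j$, and a Lipschitz partition of unity $(\zeta_j)$ on the unit circle of $\mathbb M$ such that $|A-M_j|\le\eta$ whenever $\zeta_j(A)\neq0$. Let $a_j\triangleq\kappa|R|\zeta_j(-R/|R|)$, with $a_j\triangleq0$ where $R=0$. Then $0\le a_j\in\mathcal S(L^1)$, and
\begin{equation}\label{dec}
\sum_j\norm{a_j}_{L^1}=\alpha,\qquad\Big\lVert\kappa R+\sum_ja_jM_j\Big\rVert_{L^1}\le\eta\alpha .
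\end{equation}
For $\ell\in(0,1)$, put
\[
\bar a_j(t,x)\triangleq\int\chi(s)a_j(t,x-\ell se_j)\,ds,\qquad\mathcal D\triangleq\sup_{t\le T}\sum_j\norm{\bar a_j-a_j}_{L^1}.
\]
The set $\{a_j(t):t\le T\}$ is compact in $L^1$, so $\mathcal D\to0$ path-wise as $\ell\to0$. Since $\mathcal D\le2\bar\alpha$, we can fix $\ell$ with $\norm{\mathcal D}_{L^p(\Omega)}\le\eta$. Define
\[
\mathcal A\triangleq\ell^{-1}\sum_j\int\chi'(s)(G_{e_j}*a_j)(t,x-\ell se_j)\,ds .
\]
We have $\dv(G_{e_j}*a_j)=\PP(e_ja_j)$. An integration by parts in $s$ therefore gives
\begin{equation}\label{divA}
\PP\dv\mathcal A=\sum_j\PP\big(e_j(e_j\cdot\nabla\bar a_j)\big)=\PP\dv\sum_j\bar a_jM_j .
\end{equation}

Choose $\mathbb M$-valued trigonometric polynomials $\tilde G_j$ and $h>0$ such that
\begin{equation}\label{Gt}
\norm{G_{e_j}(\cdot-x')-\tilde G_j}_{L^1}\le\eta\ell\qquad\text{for all }|x'|\le h .
\end{equation}
Partition $\T$ into finitely many squares $\mathcal C$ of diameter at most $h$, and let $I$ be the finite set of pairs $i=(j,\mathcal C)$. For such a pair, write $e_i\triangleq e_j$, $\tilde G_i\triangleq\tilde G_j$, and $c_i(t)\triangleq\int_{\mathcal C}a_j(t,x)\,dx$. Thus $c_i\ge0$ and $\sum_ic_i=\alpha$.

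Next, choose points $x_i\in\mathcal C$ and $\mathfrak d>0$ such that, on $\T$,
\begin{equation}\label{sep}
|(x_i+\ell se_i)-(x_{i'}+\ell(s-1)e_{i'})|\ge2\mathfrak d\qquad\text{for all }i,i'\in I,\ s\in[1,2].
\end{equation}
This is possible. For $i=i'$ the left side equals $\ell$. For $i\ne i'$ it can vanish only if $x_i-x_{i'}$ lies on a fixed segment, which excludes a null set of choices. Compactness then provides $\mathfrak d$. Finally, set
\[
\Phi_i\triangleq\ell^{-1}\int\chi'(s)\tilde G_i(\cdot-x_i-\ell se_i)\,ds,\qquad\bar S(t)\triangleq\sum_ic_i(t)\Phi_i .
\]
Splitting the convolutions in $\mathcal A$ over the squares and using \eqref{Gt}, we obtain
\begin{equation}\label{SA}
\norm{\bar S-\mathcal A}_{L^1}\le\norm{\chi'}_{L^1}\eta\alpha .
\end{equation}

\subsubsection{The perturbation}
Let $\tau\triangleq\ell/\mu$, $t_n\triangleq n\tau$, and $\alpha_n\triangleq\alpha(t_n)$ for $n\ge0$; in particular $\alpha_0=0$. At time $t_n$ we launch one block of amplitude $\alpha_n$ from the site that has been most neglected so far. Precisely, fix an order on $I$ and let $i_n$ be the first index that maximizes
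\[
\sum_{k\le n}c_i(t_k)-\sum_{k<n}\alpha_k1_{\{i_k=i\}}.
\]
Then $i_n$ is $\mathcal F_{t_n}$-measurable. We claim that
\begin{equation}\label{greedy}
D_i^n\triangleq\sum_{k\le n}\big(c_i(t_k)-\alpha_k1_{\{i_k=i\}}\big)\quad\text{satisfies}\quad|D_i^n|\le|I|\bar\alpha\quad\text{for }t_n\le T .
\end{equation}
Indeed, the quantities being maximized sum over $i$ to $\alpha_n\ge0$, so $D^n_{i_n}\ge-\alpha_n$. For $i\ne i_n$ we have $D_i^n\ge D_i^{n-1}$, where $D_i^{-1}\triangleq0$. By induction $D_i^n\ge-\bar\alpha$ for all $i$. Since $\sum_iD_i^n=0$, the claim follows.

Apply Lemma \ref{block} to each $e_j$, with the present $\eta$. Put
\[
X_n(t)\triangleq x_{i_n}+\mu(t-t_n)e_{i_n},\qquad\chi_n(t)\triangleq\chi(t/\tau-n),\qquad\dot\chi_n(t)\triangleq\chi'(t/\tau-n).
\]
Let $W^n,E^n,\rho^n,\tilde G^n$ denote $W_\lambda,E_\lambda,\rho_\lambda,\tilde G_{i_n}$, taken for the direction $e_{i_n}$ and evaluated at $x-X_n(t)$. Let $M^n\triangleq e_{i_n}\ot e_{i_n}$. We define $w\triangleq w^{(p)}+w^{(c)}$, where
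\begin{align*}
w^{(p)}&\triangleq\sum_{n\ge0}\alpha_n\chi_nW^n,\qquad S\triangleq\ell^{-1}\sum_{n\ge0}\alpha_n\dot\chi_n\tilde G^n,\\
w^{(c)}(t)&\triangleq-\int_0^te^{-(t-s)\Lambda^{\gamma_1}}\PP\dv(S-\bar S)(s)\,ds .
\end{align*}
The $n$-th terms are supported in $(t_n,t_{n+2})$ and are determined by $\mathcal F_{t_n}$. Hence $w$ is adapted and continuous, and $w(0)=0$. At most two consecutive terms are non-zero at any time, and $\sum_n\chi_n=1$ for $t\ge\tau$.

We now show that $w^{(c)}$ is negligible. The process $S-\bar S$ takes values in a finite-dimensional space of trigonometric polynomials that does not depend on $\lambda$. In that space, with constants independent of $\lambda$, the $n$-th term of $S$ is $O(\bar\alpha)$, and its full time integral equals $\tau\alpha_n\Phi_{i_n}$. By \eqref{greedy} and the convergence of Riemann sums,
\[
\int_0^tS\,ds=\tau\sum_{t_n\le t}\alpha_n\Phi_{i_n}+O(\tau\bar\alpha)=\sum_i\Phi_i\,\tau\sum_{t_n\le t}c_i(t_n)+O(\tau\bar\alpha)=\int_0^t\bar S\,ds+o(1).
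\]
Integrating by parts in $s$ in the definition of $w^{(c)}$ now gives
\begin{equation}\label{wc}
\norm{w^{(c)}}_H=o(1).
\end{equation}
By uniform continuity, $\alpha_n=\alpha(t)+o(1)$ whenever $\chi_n(t)\ne0$. Thus Lemma \ref{block} (b)--(c), Lemma \ref{weak}, and \eqref{wc} yield
\begin{equation}\label{west}
\norm{w}_H^2\le C_0^2\alpha^2+o(1),\qquad\norm{w}_{L^1}+\max_{f\in\mathcal Y}|\langle w,f\rangle_H|=o(1).
\end{equation}

\subsubsection{The new Reynolds stress}
We have $\tau^{-1}W^n=\ell^{-1}\dv\mathcal B(\mu W^n)$. By Lemma \ref{block} (a) and the definition of $w^{(c)}$,
\[
\mathcal Lw=\PP\dv\Big[\sum_n\alpha_n\chi_n(-\rho^nM^n+E^n)+\ell^{-1}\sum_n\alpha_n\dot\chi_n\big(\mathcal B(\mu W^n)-\tilde G^n\big)+\bar S\Big].
\]
In view of \eqref{divA}, the pair $(y+w,R')$ solves \eqref{relax} with
\begin{equation}\label{Rnew}
R'\triangleq(1-\kappa)R+R_M+R_A+R_L+R_I,
\end{equation}
where the main stress and the approximation, linear, and interaction errors are
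\begin{align*}
R_M&\triangleq\sum_n\alpha_n\chi_n\big[-\rho^nM^n+\Gamma\alpha_n\chi_n\Q(W^n,W^n)\big],\\
R_A&\triangleq\kappa R+\sum_j\bar a_jM_j+\bar S-\mathcal A,\\
R_L&\triangleq\sum_n\alpha_n\big[\chi_nE^n+\ell^{-1}\dot\chi_n\big(\mathcal B(\mu W^n)-\tilde G^n\big)\big],\\
R_I&\triangleq2\Gamma\Q(y,w)+\Gamma\Q(w^{(c)},2w^{(p)}+w^{(c)})+2\Gamma\sum_n\alpha_n\alpha_{n+1}\chi_n\chi_{n+1}\Q(W^n,W^{n+1}).
\end{align*}
Every term is adapted, is continuous in $L^1$, and vanishes at $t=0$. On any interval $[0,T']$, both $\norm{w}_H$ and $\norm{R'}_{L^1}$ are bounded by a polynomial in the suprema of $\Gamma$, $m$, and $\norm{y}_H$ over $[0,T']$. By \eqref{Qbound} and Lemma \ref{block}, this polynomial can be taken independent of large $\lambda$. In particular $(y+w,R')$ is admissible.

\subsubsection{Bounds on $R_M$, the main stress}
Let $t\ge\tau$. Since $\norm{\rho^n}_{L^1}=1$ and $\norm{\Q(W^n,W^n)}_{L^1}\le C_0^2$, replacing $\alpha_n$ by $\alpha(t)$ changes $R_M(t)$ by $o(1)$ in $L^1$. Apply Lemma \ref{block} (d) with $a=\Gamma\alpha\chi_n\le c_0$. As $\sum_n\chi_n=1$ and $\sum_n\chi_n^2\ge\frac12$,
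\begin{equation}\label{RM}
\norm{R_M}_{L^1}\le\sum_n\alpha\chi_n(1-c_0\Gamma\alpha\chi_n)+o(1)\le\alpha-\tfrac{c_0}{2}\Gamma\alpha^2+o(1).
\end{equation}
For $t\le\tau$ we have $R_M=0$, because $\alpha_0=0$. Since $\alpha-\frac{c_0}{2}\Gamma\alpha^2\ge0$, the final bound in \eqref{RM} holds there as well.

\subsubsection{Bounds on $R_A$ and $R_L$, the approximation and linear errors}
By \eqref{dec} and \eqref{SA} for $R_A$, and by Lemma \ref{block} (a), (c) and \eqref{Gt} for $R_L$,
\begin{equation}\label{RAL}
\norm{R_A}_{L^1}+\norm{R_L}_{L^1}\le C_\chi\eta\bar\alpha+\mathcal D+o(1),
\end{equation}
where $C_\chi$ depends only on $\chi$.

\subsubsection{Bounds on $R_I$, the interaction error}
The first term of $R_I$ is $o(1)$ in $L^1$ by \eqref{west} and Lemma \ref{weak}, since $y([0,T])$ is compact in $H$. The second is $o(1)$ by \eqref{Qbound} and \eqref{wc}.

For the third, suppose that $\chi_n\chi_{n+1}(t)\ne0$. Then $t/\tau-n\in[1,2]$, and \eqref{sep} gives $|X_n-X_{n+1}|\ge2\mathfrak d$. Every point of $\T$ is therefore at distance at least $\mathfrak d$ from one of the two centers. By \eqref{Qbound} and Lemma \ref{block} (b)--(c),
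\[
\norm{\Q(W^n,W^{n+1})}_{L^1}\le2C_0\max\Big(\int_{|x|\ge\mathfrak d}\mathcal E(W_\lambda)\,dx\Big)^{1/2}=o(1),
\]
where the maximum is over the finitely many directions $e_j$. Hence
\begin{equation}\label{RI}
\norm{R_I}_{L^1}=o(1).
\end{equation}

\subsubsection{Conclusion}
We have $\norm{(1-\kappa)R}_{L^1}=m-\alpha$. Combining this with \eqref{Rnew}--\eqref{RI} gives, on $[0,T]$,
\[
\norm{R'}_{L^1}\le m-\tfrac{c_0}{2}\Gamma\alpha^2+C_\chi\eta\bar\alpha+\mathcal D+o(1).
\]
Let $Z_\lambda$ be the smallest non-negative random variable for which \eqref{step} holds on $[0,T]$. By the last display and \eqref{west}, $\limsup_{\lambda\to\infty}Z_\lambda\le C_\chi\eta\bar\alpha+\mathcal D$ almost surely. For large $\lambda$, the variables $Z_\lambda$ are dominated by a fixed polynomial in the suprema over $[0,T]$ of $\Gamma$, $m$, $\norm{y}_H$, and $\norm{f}_H$ for $f\in\mathcal Y$. This polynomial belongs to $L^p(\Omega)$. The reverse Fatou lemma therefore yields
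\[
\limsup_{\lambda\to\infty}\norm{Z_\lambda}_{L^p(\Omega)}\le\eta\big(1+C_\chi\norm{\bar\alpha}_{L^p(\Omega)}\big).
\]
Since $\bar\alpha$ does not depend on $\eta$, we may choose $\eta$ at the outset so that the right side is less than $\epsilon$. Taking $\lambda$ large completes the proof of Proposition \ref{P2}, and hence of Theorem \ref{T1}. \qed

\end{document}
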